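\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\xparagraph}[1]{\medskip\noindent\textbf{#1}~}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem-non}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal Exponents for Parallel Repetition\\ via Multiscale Subsampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

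\begin{document}
\maketitle

\begin{abstract}
Parallel repetition theorems bound the probability of winning $n$ simultaneous copies of a game of value $1-\eps$. For two-player games with arbitrary predicates and $q$ possible answers, Holenstein (STOC '07) proved the bound $\exp(-\Omega(\eps^3n/\log q))$, while a counterexample of Raz (FOCS '08) shows that the exponent of $\eps$ cannot be smaller than $2$. We prove the bound $\exp(-\Omega(\eps^2n/(\log q\cdot\log(2/\eps))))$, so the correct exponent is $2$. For $k$-player free games, which underlie Arthur--Merlin protocols with $k$ Merlins, we prove the bound $\exp(-\Omega(\eps n/(k^4\log(kq/\eps))))$, so the correct exponent is $1$. Here the previous exponent was $2$, even for two players (Barak, Rao, Raz, Rosen, and Shaltiel, RANDOM '09). Both bounds also apply to players who may lose $\eps n/4$ of the copies. As in subsampling theorems for constraint satisfaction problems, the proofs summarize a strategy by a short seed. The improvement comes from using seeds of all sizes at once.
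\end{abstract}

\tableofcontents

\section{Introduction}

In a one-round game, a verifier sends a question to each of several non-communicating players and then judges their answers. The value $\omega(G)$ of a game $G$ is the largest acceptance probability that the players can achieve. Two operations on games are basic to the study of interactive proofs. \emph{Subsampling} keeps a few random questions, and aims to preserve the value. \emph{Parallel repetition} plays $n$ independent copies at once, and aims to drive the value down.

Subsampling is by now well understood. Building on \cite{GGR98,BHHS11}, Bernasconi, Castiglioni, Celli, Farina, and Malavolta \cite{BCCFM26} proved a subsampling theorem whose sample size is polynomial in the arity, the inverse error, and the logarithm of the alphabet size. They used it to complete the proof of Aaronson, Impagliazzo, and Moshkovitz \cite{AIM14} that $\AM(\poly)=\AM$, and they asked for the right dependence on the error. For value estimation with fixed arity and alphabet, this dependence is now known \cite{BW26} (see also \cite{BK26} for Max-Cut). Golowich \cite{Gol26} has addressed the corresponding question for the time needed to approximate free games.

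For repetition, the dependence on the error is an older question. If $\omega(G)=1-\eps$, then the value of the repeated game $G^n$ decays exponentially in $n$ \cite{Raz98}. What power of $\eps$ governs the rate? For arbitrary two-player games the answer has been known to lie between $2$ and $3$ since 2008 \cite{Hol09,Raz11}, and to our knowledge this gap has remained open. Our main result closes it.

\begin{theorem-non}[Informal version of Theorem~\ref{thm:general}]
Every two-player game with value $1-\eps$ and $q$ possible answers satisfies
\[
\omega(G^n)\le\exp\left(-\Omega\left(\frac{\eps^2\,n}{\log q\cdot\log(2/\eps)}\right)\right).
\]
\end{theorem-non}

We also determine the exponent for free games with any number of players. The next two subsections compare both results with earlier work.

\subsection{General Two-Player Games}

Raz's original theorem \cite{Raz98} gives $\omega(G^n)\le\exp(-\Omega(\eps^{32}n/\log q))$, and Holenstein \cite{Hol09} lowered the exponent from $32$ to $3$. The exponent $2$ was subsequently reached under additional assumptions. Rao \cite{Rao11} obtained it for \emph{projection} games, in which one player's answer determines the only acceptable answer of the other; see also \cite{DS14}. For arbitrary predicates, it was obtained when the questions are independent \cite{BRRRS09} or are drawn from an expander \cite{RR12}. Braverman and Garg \cite{BG15} treated the different regime of games with small value.

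In the other direction, Raz \cite{Raz11} showed that the odd cycle game, which has binary answers, satisfies $\omega(G^n)\ge\exp(-O(\eps^2n))$ for $n\ge1/\eps^2$. Feige and Verbitsky \cite{FV02} showed that some dependence on $q$ is unavoidable. Our theorem assumes nothing about the predicate or the questions, and its dependence on $\eps$ matches Raz's example up to the factor $\log(2/\eps)$.

\subsection{Free Games and Arthur--Merlin Protocols}

A game is \emph{free} if the players' questions are independent. The class $\AM(k)$ of \cite{AIM14} consists of the languages decided by $k$-player free games with an efficient verifier.

Raz's counterexample is not free, so one may hope for \emph{strong} parallel repetition, that is, for a rate linear in $\eps$. Barak, Rao, Raz, Rosen, and Shaltiel \cite{BRRRS09} proved this for two-player free projection games. For two-player free games with arbitrary predicates, their rate is $\Omega(\eps^2/\log q)$. For $k$ players, the rate $\eps^2/(\poly(k)\log q)$ follows from the work of Chung, Wu, and Yuen \cite{CWY15}. They also obtained the exponent $3/2$ for entangled players, in terms of the entangled value. We obtain a rate that is linear in $\eps$ up to a logarithm.

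\begin{theorem-non}[Informal version of Theorem~\ref{thm:free}]
Every $k$-player free game with value $1-\eps$ and $q$ possible answers satisfies
\[
\omega(G^n)\le\exp\left(-\Omega\left(\frac{\eps\,n}{k^4\log(kq/\eps)}\right)\right).
\]
\end{theorem-non}

The exponent is optimal, since playing the copies independently gives $\omega(G^n)\ge(1-\eps)^n$. For two players and $q\ge1/\eps$, the rate is $\Omega(\eps/\log q)$ with no additional loss. As a consequence, $\AM(k)$ protocols with completeness close to $1$ can be amplified with a number of repetitions nearly linear in the inverse gap (Section~\ref{sec:applications}).

\subsection{Technical Overview}

Suppose that two players win $G^n$ with probability $e^{-K}$. We want a strategy for a single copy whose loss is about $\sqrt{K\log q/n}$. In the subsampling proofs of \cite{GGR98,BHHS11,BCCFM26}, the labels of a few random variables form a \emph{seed}, against which all other variables can best respond. Our seed consists of the second player's answers on $\ell$ random copies. The argument has two steps.

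\begin{enumerate}
\item[(i)] \textbf{Seed lemma.} Condition on winning, and fix a target copy. A seed of size $\ell$ leaks about $\ell\log q/n$ nats on the target's questions, and it leaves about $K/\ell$ nats of correlation between the target's answers.
\item[(ii)] \textbf{Rounding lemma.} The players try to sample a common seed using shared randomness, and then answer independently given the seed.
\end{enumerate}

Step (i) uses known tools: the dependency-breaking variables of \cite{Raz98,Hol09}, the conditioning and chain-rule arguments of \cite{BG15}, and the correlation rounding of \cite{BRS11,RT12}. The new ingredient is in step (ii).

\xparagraph{Rounding with Seeds of Every Size.}
With a single seed, the players disagree on it with probability about $\sqrt{\ell\log q/n}$, and otherwise they lose with probability about $K/\ell$. Balancing the \emph{sum} of these terms gives $(K\log q/n)^{1/3}$, which is Holenstein's bound.

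Instead, we let the players sample nested seeds of doubling sizes, and we do not count a disagreement as a loss. If they first disagree at size $2\ell$, they still share the seed of size $\ell$, which should keep their loss near $K/\ell$. The difficulty is that disagreement is rare, so the loss could be concentrated on it. We sample with exponential clocks, a standard form of correlated sampling \cite{KT02,Hol09,AS19}, and we bound the \emph{joint law} of the two outcomes on the event that they differ. This law has a density of small $L_2$ norm with respect to two independent samples (Lemma~\ref{lem:clocks}). By Cauchy--Schwarz, each scale then costs the \emph{geometric mean} of leakage and correlation:
\[
\sqrt{\frac{\ell\log q}{n}\cdot\frac K\ell}=\sqrt{\frac{K\log q}{n}}.
\]
There are $O(\log(2/\eps))$ scales, which accounts for the logarithm in the theorem.

\xparagraph{A Relative Subsampling Lemma.}
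In a free game, we view the $n$ questions of one player as a subsample of all pairs (copy, question). Conditioning on winning changes the law of the other players' questions by $K$ nats. We show that the loss of a best response on the subsample bounds its loss on fresh questions up to a factor close to $1$ and a small additive term, uniformly over all such changes. This lets us replace the players, one by one, with players who treat the copies separately.

The proof uses symmetrization and covers built by multiplicative weights, in the spirit of \cite{Zha02,SST10}. A loss of order $\rho$ is captured by a seed of size about $K/\rho$. Building the seeds for all $\rho$ from one entropy budget keeps the total error nearly linear in $K$.

\section{Games and Repetition}

We write $[n]=\{1,\dots,n\}$, and logarithms are natural unless a base is shown. We use $D(\cdot\|\cdot)$ for relative entropy and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information. For distributions $p,p'$, let $h^2(p,p')=\sum_v(\sqrt{p(v)}-\sqrt{p'(v)})^2$. The standard facts that we need are collected in Appendix~\ref{app:claims}.

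\begin{definition}[Game]
A \emph{$k$-player game} $G$ consists of finite question sets $\cY_1,\dots,\cY_k$, finite answer sets $\cB_1,\dots,\cB_k$, a distribution $\mu$ on $\prod_j\cY_j$, and a predicate $V:\prod_j\cY_j\times\prod_j\cB_j\to[0,1]$. Its value is
\[
\omega(G)=\max_{(g_j:\cY_j\to\cB_j)_{j\in[k]}}\ \E_{y\sim\mu}\,V\big(y_1,\dots,y_k,g_1(y_1),\dots,g_k(y_k)\big).
\]
The game is \emph{free} if $\mu$ is a product distribution. We call $1-V$ the \emph{loss}.
\end{definition}

Private or shared randomness does not increase the value. Throughout, $\eps=1-\omega(G)>0$, and $q\ge2$ is an upper bound on the size of the answer sets. In a two-player game, Alice receives $x$ and answers $a$, while Bob receives $y$ and answers $b$.

\begin{definition}[Repetition]
In $G^n$, the verifier draws $n$ independent tuples from $\mu$. Each player sees their own $n$ questions and returns $n$ answers. We write $\tau_n(G)$ for the largest probability, over all strategies, that the total loss over the $n$ copies is at most $\eps n/4$.
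\end{definition}

For a Boolean predicate, $\omega(G^n)$ is the largest probability of winning all copies. Hence $\omega(G^n)\le\tau_n(G)$, and it suffices to bound $\tau_n(G)$. Playing $M$ blocks of $n$ copies independently shows that
\begin{equation}\label{eq:super}
\tau_{Mn}(G)\ge\tau_n(G)^M.
\end{equation}
Thus, if $\tau_n(G)>e^{-\kappa n}$ for some $n$, then the same holds for every multiple of $n$.

\section{Repetition Theorems}

In this section we state three lemmas and derive both theorems from them. The first lemma extracts a sequence of seeds from a good strategy for $G^n$.

\begin{lemma}[Seed Lemma]\label{lem:seed}
Let $G$ be a two-player game in which Bob has at most $q$ answers. Suppose that $4$ divides $n$ and that $\tau_n(G)\ge e^{-K}$. Then there are finitely supported random variables $x,y,a,b,R_0,\dots,R_{n/4}$ with joint law $Q$, where each $R_{\ell-1}$ is a function of $R_\ell$, such that:
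\begin{enumerate}
\item[(a)] $\E[1-V(x,y,a,b)]\le\eps/4$ and $D(Q_{xy}\|\mu)\le K/n$;
\item[(b)] $I(x;R_\ell,b\mid y)\le2K/n$ for every $\ell$;
\item[(c)] $I(y;R_\ell\mid x)\le4(K+\ell\log q)/n$ for every $\ell$;
\item[(d)] $\sum_{\ell=0}^{n/4}I(a;y,b\mid x,R_\ell)\le K$.
\end{enumerate}
\end{lemma}

The second lemma turns nested seeds into a strategy for one copy. Here $\delta_t$ measures the leakage of the $t$-th seed, and $\lambda_t$ bounds the loss of players who share that seed.

\begin{lemma}[Rounding Lemma]\label{lem:rounding}
Let $G$ be a two-player game. Let $x,y,a,b,S_0,\dots,S_T$ be finitely supported random variables with joint law $Q$, where each $S_{t-1}$ is a function of $S_t$. Put $\lambda_{-1}=1$ and, for $0\le t\le T$,
\begin{align*}
\delta_t&=I(x;S_t\mid y)+I(y;S_t\mid x),\\
\lambda_t&=2\,\E[1-V(x,y,a,b)]+2\,I(x;S_t,b\mid y)+2\,I(a;y,b\mid x,S_t).
\end{align*}
Then
\[
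1-\omega(G)\le\|Q_{xy}-\mu\|_{\mathrm{TV}}+4\sum_{t=0}^T\sqrt{\delta_t\lambda_{t-1}}+\lambda_T.
\]
\end{lemma}

\begin{theorem}[General Games]\label{thm:general}
There is an absolute constant $c>0$ such that the following holds. If $G$ is a two-player game of value $1-\eps$ in which one of the players has at most $q$ answers, then for every $n$,
\[
\tau_n(G)\le\exp\left(-\frac{c\,\eps^2n}{\log q\cdot\log(2/\eps)}\right).
\]
\end{theorem}

\begin{proof}
By symmetry, assume that Bob has at most $q$ answers. Let $T=\lceil\log_2(16/\eps)\rceil$, so that $16/\eps\le2^T\le32/\eps$. Let $\kappa=c_0\eps^2/(T\log q)$ for a small absolute constant $c_0$, and suppose for a contradiction that $\tau_n(G)>e^{-\kappa n}$. By \eqref{eq:super}, we may assume that $4$ divides $n$ and that $\kappa n\ge1$. Set
\[
K=\lceil\kappa n\rceil,\qquad\theta=\frac{K\log q}{n}\le\frac{2c_0\eps^2}{T},
\]
and note that $K/n\le1.5\,\theta$. Apply Lemma~\ref{lem:seed}, and write $c_\ell=I(a;y,b\mid x,R_\ell)$.

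For $0\le t\le T$, consider the window $2^tK\le\ell<2^{t+1}K$. These windows are disjoint. They lie in $[0,n/4]$, because $2^{T+1}K/n\le96\,\theta/\eps\le1/4$ for small $c_0$. Let $Kw_t$ be the sum of $c_\ell$ over the $t$-th window, so that $\sum_tw_t\le1$ by (d). The window contains $2^tK$ integers, so one of them, say $\ell_t$, satisfies $c_{\ell_t}\le2^{-t}w_t$.

We apply Lemma~\ref{lem:rounding} with $S_t=R_{\ell_t}$. By (a), (b), and (c), for small $c_0$,
\begin{align*}
\delta_t&\le\frac{6K}{n}+8\cdot2^t\theta\le17\cdot2^t\theta,\\
\lambda_t&\le\frac\eps2+\frac{4K}n+2^{1-t}w_t\le\frac{5\eps}8+2^{1-t}w_t.
\end{align*}
In particular, $\lambda_T\le3\eps/4$. For $1\le t\le T$ we get $\delta_t\lambda_{t-1}\le17\theta\,(2^t\eps+4w_{t-1})$. Hence
\[
\sum_{t=0}^T\sqrt{\delta_t\lambda_{t-1}}
\le\sqrt{17\theta}\left(1+\sqrt\eps\sum_{t=1}^T2^{t/2}+2\sum_{t=1}^T\sqrt{w_{t-1}}\right)
\le\sqrt{17\theta}\,\big(21+2\sqrt T\big),
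\]
where we used $2^T\le32/\eps$ and Cauchy--Schwarz. Finally, (a) and Pinsker's inequality give $\|Q_{xy}-\mu\|_{\mathrm{TV}}\le\sqrt\theta$. Lemma~\ref{lem:rounding} therefore yields
\[
\eps\le\frac{3\eps}4+O\big(\sqrt{\theta T}\big)\le\frac{3\eps}4+O(\sqrt{c_0})\,\eps,
\]
which is false for small $c_0$. Since $T=O(\log(2/\eps))$, the theorem follows.
\end{proof}

The third lemma is the tool for free games. In the application, $\cZ$ is the set of inputs of the other players, and $\phi_{i,y,b}$ is the loss in copy $i$ when one player answers question $y$ with $b$. We write $\ip\nu\phi=\E_{z\sim\nu}\phi(z)$.

\begin{lemma}[Relative Subsampling Lemma]\label{lem:relative}
Let $\nu_0$ and $\mu$ be distributions on finite sets $\cZ$ and $\cY$, and let $|\cB|\le q$. For $i\in[n]$, $y\in\cY$, and $b\in\cB$, let $\phi_{i,y,b}:\cZ\to[0,1]$. For a distribution $\nu$ on $\cZ$, define
\[
r_\nu(i,y)=\min_{b\in\cB}\ip{\nu}{\phi_{i,y,b}}.
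\]
Let $0<\gamma\le1$ and $1\le K\le n$. With probability at least $1-e^{-K}$ over $Y\sim\mu^n$, every $\nu$ with $D(\nu\|\nu_0)\le K$ satisfies
\[
\sum_{i=1}^n\E_{y\sim\mu}\,r_\nu(i,y)\le(1+\gamma)^4\sum_{i=1}^nr_\nu(i,Y_i)+\frac{200K}{\gamma^3}\log\frac{8qn}{K}.
\]
\end{lemma}

\begin{theorem}[Free Games]\label{thm:free}
There is an absolute constant $c>0$ such that the following holds. If $G$ is a $k$-player free game of value $1-\eps$ in which each player has at most $q$ answers, then for every $n$,
\[
\tau_n(G)\le\exp\left(-\frac{c\,\eps n}{k^4\log(kq/\eps)}\right).
\]
\end{theorem}

\begin{proof}
Let $\gamma=1/(10k)$ and $\kappa=c_0\eps/(k^4\log(kq/\eps))$ for a small absolute constant $c_0$. Suppose that $\tau_n(G)>e^{-\kappa n}$. By \eqref{eq:super}, we may take $n$ so large that $e^{-\kappa n}\le(\gamma/4)^k$. Put $K=2\kappa n$, so that $1\le K\le n$. Let
\[
\Gamma=200\gamma^{-3}K\log(4q/\kappa)
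\]
be the additive term in Lemma~\ref{lem:relative}.

In a \emph{$j$-hybrid}, players $1,\dots,j$ use arbitrary strategies for $G^n$. Each of the remaining players uses, in each copy $i$, a function of their $i$-th question only. The \emph{cost} of the hybrid is its total loss, averaged over the questions of players $j+1,\dots,k$. It is a function of the questions of the first $j$ players. Define
\[
p_j=e^{-\kappa n}(\gamma/4)^{k-j},\qquad
\Lambda_k=\frac{\eps n}4,\qquad
\Lambda_{j-1}=(1+\gamma)\big((1+\gamma)^4\Lambda_j+\Gamma\big).
\]
We show by downward induction that some $j$-hybrid has cost at most $\Lambda_j$ with probability at least $p_j$. For $j=k$, this is our assumption.

Fix such a hybrid with $j\ge1$. Let $Y$ be the question vector of player $j$. Let $Z$ consist of the question vectors of players $1,\dots,j-1$, and let $\nu_0$ be its law. As the game is free, $Y$ and $Z$ are independent. Let $\phi_{i,y,b}(Z)$ be the loss in copy $i$ when player $j$ has question $y$ and answer $b$ there, averaged over the questions of the later players. Let $N(Y)$ be the set of $Z$ for which the cost at $(Z,Y)$ is at most $\Lambda_j$.

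Since $\E\,\nu_0(N(Y))\ge p_j$, we have $\nu_0(N(Y))\ge p_j/2$ with probability at least $p_j/2$. Moreover, $p_j/2>e^{-K}$. We can therefore fix a vector $Y$ for which both this inequality and the conclusion of Lemma~\ref{lem:relative} hold. Let $\nu$ be $\nu_0$ conditioned on $N(Y)$. Then $D(\nu\|\nu_0)\le K$, and the answers of player $j$ on $Y$ show that $\sum_ir_\nu(i,Y_i)\le\Lambda_j$.

Now let player $j$ answer question $y$ in copy $i$ with a minimizer in the definition of $r_\nu(i,y)$. This gives a $(j-1)$-hybrid whose expected cost under $\nu$ is
\[
\sum_i\E_y\,r_\nu(i,y)\le(1+\gamma)^4\Lambda_j+\Gamma.
\]
By Markov's inequality, its cost is at most $\Lambda_{j-1}$ with $\nu$-probability at least $\gamma/2$. The $\nu_0$-probability of this event is at least $p_j\gamma/4=p_{j-1}$, which completes the induction.

A $0$-hybrid plays $n$ ordinary strategies for $G$, so its cost is a constant that is at least $\eps n$. Since $p_0>0$ and $(1+\gamma)^{5k}\le2$,
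\[
\eps n\le\Lambda_0\le2(\Lambda_k+k\Gamma)=\frac{\eps n}2+O\big(k^4\kappa n\log(4q/\kappa)\big)
\le\frac{\eps n}2+O\big(c_0\log(1/c_0)\big)\,\eps n.
\]
This is false for small $c_0$.
\end{proof}

\section{Proof of Lemma~\ref{lem:seed} (Seed Lemma)}

\subsection{Building the Seeds}

Fix a deterministic strategy attaining $\tau_n(G)$. Let $\pi$ be a uniformly random permutation of $[n]$, independent of the questions. Let $(X_j,Y_j,A_j,B_j)$ be the questions and answers in copy $\pi(j)$; we call $j$ a \emph{position}. Let $P$ be the resulting law. Under $P$, the pairs $(X_j,Y_j)$ are i.i.d.\ with law $\mu$ and are independent of $\pi$. The vector $A$ is a function of $(\pi,X)$, and $B$ is a function of $(\pi,Y)$.

Let $Q$ be $P$ conditioned on the total loss being at most $\eps n/4$. Then $D(Q\|P)\le K$. From now on, all expectations and information quantities refer to $Q$.

The conditioning event does not depend on $\pi$. Hence $Q$ is invariant under permuting the positions by a fixed permutation $\sigma$ while replacing $\pi$ with $\pi\circ\sigma$. Conditioning on $\pi\circ\sigma$ is the same as conditioning on $\pi$. Information quantities conditioned on $\pi$ are therefore unchanged when the positions are permuted, and we refer to this as \emph{symmetry}.

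Let $m=n/2$, and for $0\le\ell\le n/4$ define
\[
(x,y,a,b)=(X_m,Y_m,A_m,B_m),\qquad
R_\ell=(\pi,\,X_{<m},\,Y_{>m},\,Y_{\le\ell},\,B_{\le\ell}).
\]
Clearly $R_{\ell-1}$ is a function of $R_\ell$. All positions have the same marginal law under $Q$, so the expected loss at position $m$ is at most $\eps/4$. For the same reason, Claim~\ref{clm:info}(i) gives $n\,D(Q_{xy}\|\mu)\le K$. This proves (a).

\subsection{Bounding the Leakage}

For (b), let $\Omega'=(\pi,X_{<m},Y)$. Under $P$ and given $\Omega'$, the variables $X_m,\dots,X_n$ are independent, and $X_j$ has law $\mu(\cdot\mid Y_j)$. By Claim~\ref{clm:info}(i),
\[
\sum_{j=m}^n\E\,D\big(Q_{X_j\mid\Omega'}\,\big\|\,\mu(\cdot\mid Y_j)\big)\le K.
\]
By symmetry the terms are equal, so each is at most $2K/n$. Since $(y,R_\ell,b)$ is a function of $\Omega'$, Claim~\ref{clm:info}(iii) gives $I(x;R_\ell,b\mid y)\le I(x;\Omega'\mid y)\le2K/n$.

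For (c), let $\Omega=(\pi,X_{\le m},Y_{>m})$, so that $(x,R_\ell)$ is the same as $(\Omega,Y_{\le\ell},B_{\le\ell})$. Under $P$ and given $(\Omega,Y_{\le\ell})$, the variables $Y_{\ell+1},\dots,Y_m$ are independent, and $Y_j$ has law $\mu(\cdot\mid X_j)$. The variable $B_{\le\ell}$ takes at most $q^\ell$ values. By Claim~\ref{clm:info}(i),
\[
\sum_{j=\ell+1}^m\E\,D\big(Q_{Y_j\mid\Omega,Y_{\le\ell},B_{\le\ell}}\,\big\|\,\mu(\cdot\mid X_j)\big)\le K+\ell\log q.
\]
There are $m-\ell\ge n/4$ terms, and by symmetry they are equal. By Claim~\ref{clm:info}(iii), the term $j=m$ is at least $I(y;R_\ell\mid x)$. This proves (c).

\subsection{Bounding the Correlation}

Since $a$ is a function of $(\pi,X)$,
\[
I(a;y,b\mid x,R_\ell)\le I(X;Y_m,B_m\mid\Omega,Y_{\le\ell},B_{\le\ell})
=I(X;Y_{\ell+1},B_{\ell+1}\mid\Omega,Y_{\le\ell},B_{\le\ell}).
\]
The equality follows by exchanging positions $\ell+1$ and $m$. By the chain rule, the sum over $\ell$ is at most $I(X;Y,B\mid\Omega)=I(X;Y\mid\Omega)$. Under $P$, the vectors $X$ and $Y$ are independent given $\Omega$. Claim~\ref{clm:info}(ii) thus gives $I(X;Y\mid\Omega)\le K$, which proves (d). \qed

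\section{Proof of Lemma~\ref{lem:rounding} (Rounding Lemma)}

We first analyze one step of correlated sampling. We then run such steps down the tree of seeds and add up their contributions.

\subsection{The Law of a Disagreement}

Let $p,p'$ be distributions on a finite set. Give each element $v$ an independent exponential random variable $E_v$ of mean $1$, called its \emph{clock}. Alice selects the element minimizing $E_v/p(v)$, and Bob selects the element minimizing $E_v/p'(v)$, where division by zero gives $+\infty$. Their selections have laws $p$ and $p'$. Let $\Pi(v,v')$ be the probability that Alice selects $v$ and Bob selects $v'$.

\begin{lemma}\label{lem:clocks}
For every function $L$ with values in $[0,1]$,
\[
\sum_{v\ne v'}\Pi(v,v')L(v,v')\le\sqrt{8\,h^2(p,p')}\cdot\sqrt{\sum_{v,v'}p(v)p'(v')L(v,v')}.
\]
\end{lemma}

\begin{proof}
Fix $v\ne v'$ with $p(v),p'(v')>0$, and put $s=E_v/p(v)$ and $s'=E_{v'}/p'(v')$. Up to a null event, the players select $(v,v')$ exactly when
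\begin{equation}\label{eq:region}
\frac{p'(v)}{p(v)}<\frac s{s'}<\frac{p'(v')}{p(v')}
\end{equation}
and $E_w>\max\{sp(w),s'p'(w)\}$ for all $w\notin\{v,v'\}$. The pair $(s,s')$ has density $p(v)p'(v')e^{-sp(v)-s'p'(v')}$. On the region \eqref{eq:region}, we have $sp(v)\ge s'p'(v)$ and $s'p'(v')\ge sp(v')$. Therefore,
\begin{align*}
\Pi(v,v')&=p(v)p'(v')\iint\exp\Big(-\sum_w\max\{sp(w),s'p'(w)\}\Big)\,ds\,ds'\\
&\le p(v)p'(v')\iint e^{-\max\{s,s'\}}\,ds\,ds',
\end{align*}
where both integrals are over \eqref{eq:region}, and the sum includes $v$ and $v'$.

Substitute $s=\rho s'$ and integrate out $s'$. The last integral becomes the integral of $\max\{\rho,1\}^{-2}$ over $p'(v)/p(v)<\rho<p'(v')/p(v')$. Splitting this range at $\rho=1$, we obtain
\[
\Pi(v,v')\le p(v)p'(v')\big(\zeta(v)+\xi(v')\big),
\]
where
\[
\zeta(v)=\Big(1-\frac{p'(v)}{p(v)}\Big)_+,\qquad\xi(v')=\Big(1-\frac{p(v')}{p'(v')}\Big)_+.
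\]
Moreover,
\[
\E_p\zeta^2+\E_{p'}\xi^2=\sum_{w:\,p(w)\ne p'(w)}\frac{(p(w)-p'(w))^2}{\max\{p(w),p'(w)\}}\le4h^2(p,p').
\]
Thus $(\zeta(v)+\xi(v'))^2$ has expectation at most $8h^2(p,p')$ under $p\otimes p'$. The lemma follows from Cauchy--Schwarz and $L^2\le L$.
\end{proof}

\subsection{The Strategy}

The values of $S_0,\dots,S_T$ form a rooted tree. The nodes at level $t$ are the values of $S_t$, and the root is at level $-1$. The players share an independent clock for every node.

Alice starts at the root. From a node $u$, she moves to the child $v$ minimizing $E_v/Q(v\mid x,u)$. When she reaches a leaf $v$, she privately samples her answer from $Q(a\mid x,v)$. Bob does the same with $y$ and $b$. Questions of probability zero under $Q$ are answered arbitrarily.

We bound the loss of this strategy when $(x,y)\sim Q_{xy}$. Passing to $(x,y)\sim\mu$ adds at most $\|Q_{xy}-\mu\|_{\mathrm{TV}}$.

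Fix $(x,y)$. Alice visits a node $u$ with probability $\alpha(u)=Q(u\mid x)$, and Bob visits it with probability $\beta(u)=Q(u\mid y)$. Both visit it with probability at most
\[
\chi(u)=\min\{\alpha(u),\beta(u)\}.
\]
All sums over $u$ below are restricted to nodes with $\chi(u)>0$. For such a node, let $p_u=Q(\cdot\mid x,u)$ and $p'_u=Q(\cdot\mid y,u)$ be the two distributions on its children. Let $L(v,v')$ be the expected loss when $a\sim Q(\cdot\mid x,v)$ and $b\sim Q(\cdot\mid y,v')$ are independent. By the tower property,
\[
\sum_{v,v'}p_u(v)p'_u(v')L(v,v')=L(u,u).
\]

The event that both players visit $u$ is independent of the clocks strictly below $u$. If they then move to different children $v$ and $v'$, they use disjoint sets of clocks from that point on, so their expected loss is $L(v,v')$. If they reach the same leaf $u$, their expected loss is $L(u,u)$. Splitting according to the last common node and applying Lemma~\ref{lem:clocks}, the expected loss on $(x,y)$ is at most
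\begin{equation}\label{eq:split}
\sum_{t=0}^T\ \sum_{u\text{ at level }t-1}\chi(u)\sqrt{8\,h^2(p_u,p'_u)\,L(u,u)}
\;+\sum_{u\text{ at level }T}\chi(u)L(u,u).
\end{equation}

\subsection{Conclusion of the Proof of Lemma~\ref{lem:rounding}}

It remains to average the two quantities in \eqref{eq:split} over $(x,y)\sim Q_{xy}$.

\begin{claim}\label{clm:leak}
For $0\le t\le T$, we have $\E\sum_{u\text{ at level }t-1}\chi(u)\,h^2(p_u,p'_u)\le2\delta_t$.
\end{claim}

\begin{proof}
The children of $u$ contribute
\[
\big(\sqrt{\alpha(u)}-\sqrt{\beta(u)}\big)^2+\sqrt{\alpha(u)\beta(u)}\;h^2(p_u,p'_u)\ \ge\ \chi(u)\,h^2(p_u,p'_u)
\]
to $h^2(Q_{S_t\mid x},Q_{S_t\mid y})$. By the triangle inequality for $h$ and Claim~\ref{clm:hellinger},
\[
h^2(Q_{S_t\mid x},Q_{S_t\mid y})\le2D(Q_{S_t\mid x,y}\|Q_{S_t\mid x})+2D(Q_{S_t\mid x,y}\|Q_{S_t\mid y}).
\]
The right-hand side has expectation $2\delta_t$.
\end{proof}

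\begin{claim}\label{clm:loss}
For $-1\le t\le T$, we have $\E\sum_{u\text{ at level }t}\chi(u)L(u,u)\le\lambda_t$.
\end{claim}

\begin{proof}
The case $t=-1$ is immediate. For $t\ge0$, define a law on $(x,y,S_t,a,b)$ by
\[
\widetilde Q(x,y,u,a,b)=Q(x,y)\,Q(u,b\mid y)\,Q(a\mid x,u),
\]
where the last factor is an arbitrary distribution if $Q(x,u)=0$. Since $\chi\le\beta$, the quantity in the claim is at most $\E_{\widetilde Q}[1-V]$. By Claim~\ref{clm:hellinger}, this is at most $2\E_Q[1-V]+2D(Q\|\widetilde Q)$, where $Q$ is restricted to the same five variables. By the chain rule,
\[
D(Q\|\widetilde Q)=I(x;S_t,b\mid y)+I(a;y,b\mid x,S_t).\qedhere
\]
\end{proof}

Average \eqref{eq:split} over $(x,y)$, and apply Cauchy--Schwarz jointly over $(x,y,u)$ at each level. By the two claims, the $t$-th term is at most $\sqrt{8\cdot2\delta_t\cdot\lambda_{t-1}}=4\sqrt{\delta_t\lambda_{t-1}}$, and the last term is at most $\lambda_T$. Since no strategy for $G$ has loss below $1-\omega(G)$, the lemma follows. \qed

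\section{Proof of Lemma~\ref{lem:relative} (Relative Subsampling Lemma)}

We compare $Y$ with an independent copy $Y'$. To do so, we fix the two questions in each copy and randomize only which of them belongs to $Y$.

Fix questions $y_i^0,y_i^1$ for $i\in[n]$. A \emph{point} is a pair $e=(i,\sigma)\in[n]\times\{0,1\}$, and we write $r_\nu(e)=r_\nu(i,y_i^\sigma)$. A \emph{test} is one of the at most $2qn$ functions $\phi_{i,y_i^\sigma,b}$, and a \emph{signed test} is a test together with a sign.

We use the scales $\rho_t=(1+\gamma)^{-t}$ and, for $t\ge1$, the weights $w_t=\rho_{t-2}-\rho_{t-1}$. Since $\sum_{t\ge t_0}w_t=\rho_{t_0-2}$, every $r\in[0,1]$ satisfies
\begin{equation}\label{eq:layers}
r\le\sum_{t\ge1}w_t\,\mathbb I[r\ge\rho_{t-1}],\qquad
\sum_{t\ge1}w_t\,\mathbb I[r>\rho_{t+1}]\le(1+\gamma)^3r.
\end{equation}
Also, $\sum_tw_t=1+\gamma$ and $\sum_tt\,w_t=(1+\gamma)^2/\gamma\le4/\gamma$.

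\subsection{Building the Seeds}

A \emph{seed} is now a finite multiset $\cM$ of signed tests. With $\eta=\gamma/2$, it determines the distribution and the sets of points
\[
\nu_\cM\ \propto\ \nu_0\cdot\exp\Big(\eta\sum_{\pm\phi\in\cM}\pm\phi\Big),\qquad
C_{\cM,t}=\{e:r_{\nu_\cM}(e)>\rho_t\}.
\]

\begin{claim}\label{clm:cover}
If $D(\nu\|\nu_0)\le K$, then there are seeds $\cM_1,\cM_2,\dots$ such that $\sum_tw_t|\cM_t|\le32K/\gamma^2$ and, for all $t\ge1$,
\[
\{e:r_\nu(e)\ge\rho_{t-1}\}\ \subseteq\ C_{\cM_t,t}\ \subseteq\ \{e:r_\nu(e)>\rho_{t+1}\}.
\]
\end{claim}

\begin{proof}
Start from the empty seed and proceed in phases $t=1,2,\dots$. In phase $t$, apply the following updates to the current seed $\cM$ for as long as some test $\phi$ allows one:
\begin{itemize}
\item if $\ip\nu\phi\le\rho_{t+1}$ and $\ip{\nu_\cM}\phi>\rho_t$, add $-\phi$;
\item if $\ip\nu\phi\ge\rho_{t-1}$ and $\ip{\nu_\cM}\phi\le\rho_t$, add $+\phi$.
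\end{itemize}
Adding $\pm\phi$ decreases $D(\nu\|\nu_\cM)$ by $\pm\eta\ip\nu\phi-\log\ip{\nu_\cM}{e^{\pm\eta\phi}}$. By convexity, $\log\ip{\nu_\cM}{e^{\pm\eta\phi}}\le(e^{\pm\eta}-1)\ip{\nu_\cM}\phi$.

For the first update, we use $\rho_{t+1}\le(1-\eta)\rho_t$, and the decrease is at least
\[
-\eta(1-\eta)\rho_t+(\eta-\eta^2/2)\rho_t=\eta^2\rho_t/2.
\]
For the second update, it is at least
\[
\eta(1+2\eta)\rho_t-(\eta+\eta^2)\rho_t=\eta^2\rho_t.
\]
Relative entropy is nonnegative, so every phase ends. If phase $t$ makes $m_t$ updates, then $\sum_tm_t\rho_t\le8K/\gamma^2$.

Let $\cM_t$ be the seed at the end of phase $t$. No update is available at that moment, which gives both inclusions after taking the minimum over $b$. Finally,
\[
\sum_tw_t|\cM_t|=\sum_tm_t\rho_{t-2}\le(1+\gamma)^2\cdot\frac{8K}{\gamma^2}\le\frac{32K}{\gamma^2}.\qedhere
\]
\end{proof}

\subsection{A Union Bound over the Seeds}

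Let $\sigma_1,\dots,\sigma_n$ be independent uniform bits, and set $Y_i=y_i^{\sigma_i}$ and $Y'_i=y_i^{1-\sigma_i}$. For a set $C$ of points, define
\[
\Delta(C)=\big|\{i:(i,1-\sigma_i)\in C\}\big|-(1+\gamma)\big|\{i:(i,\sigma_i)\in C\}\big|.
\]
With $\vartheta=\gamma/5$, we have $\E\,e^{\vartheta\Delta(C)}\le1$. Indeed, the expectation factorizes over $i$. An index with zero or two points in $C$ contributes at most $1$. An index with exactly one point in $C$ contributes
\[
\tfrac12\big(e^\vartheta+e^{-\vartheta(1+\gamma)}\big)\le1+\tfrac12(-\vartheta\gamma+5\vartheta^2)=1.
\]

Put $J=\log(8qn/K)\ge\log8$ and
\[
M=\sum_{t\ge1}\sum_\cM2^{-t}\,e^{-J|\cM|}\,e^{\vartheta\Delta(C_{\cM,t})}.
\]
The sets $C_{\cM,t}$ do not depend on the bits $\sigma_i$, and there are at most $4qn$ signed tests. Hence
\[
\E\,M\le(1-e^{-J})^{-4qn}\le\exp(8qn\,e^{-J})=e^K.
\]
Since $M$ is at least each of its terms, every pair $(\cM,t)$ satisfies
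\begin{equation}\label{eq:all}
\vartheta\,\Delta(C_{\cM,t})\le J|\cM|+t+\log M.
\end{equation}

\subsection{Conclusion of the Proof of Lemma~\ref{lem:relative}}

Define
\[
F(Y,Y')=\sup_{\nu:\,D(\nu\|\nu_0)\le K}\ \sum_i\big(r_\nu(i,Y'_i)-(1+\gamma)^4r_\nu(i,Y_i)\big).
\]
For a given $\nu$, \eqref{eq:layers} and Claim~\ref{clm:cover} bound the sum by $\sum_tw_t\Delta(C_{\cM_t,t})$. By \eqref{eq:all},
\[
F(Y,Y')\le\frac1\vartheta\Big(\frac{32KJ}{\gamma^2}+\frac4\gamma+(1+\gamma)\log M\Big)
\le\Gamma_0+\frac{1+\gamma}\vartheta\log M,
\]
where $\Gamma_0=180KJ/\gamma^3$. Therefore
\begin{equation}\label{eq:mgf}
\E\exp\Big(\frac\vartheta{1+\gamma}\big(F(Y,Y')-\Gamma_0\big)\Big)\le e^K.
\end{equation}

This holds for every choice of the questions $y_i^\sigma$. Drawing them independently from $\mu$ shows that it holds for independent $Y,Y'\sim\mu^n$. Now let
\[
\bar F(Y)=\sup_{\nu:\,D(\nu\|\nu_0)\le K}\ \sum_i\big(\E_y\,r_\nu(i,y)-(1+\gamma)^4r_\nu(i,Y_i)\big).
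\]
We have $\bar F(Y)\le\E_{Y'}F(Y,Y')$, so by Jensen's inequality, \eqref{eq:mgf} also holds with $\bar F$ in place of $F$. By Markov's inequality, with probability at least $1-e^{-K}$,
\[
\bar F(Y)\le\Gamma_0+\frac{2(1+\gamma)K}\vartheta\le\frac{200KJ}{\gamma^3},
\]
as required. \qed

\section{Applications}\label{sec:applications}

Because our bounds concern $\tau_n(G)$, they amplify protocols with imperfect completeness, and they do so without adding provers or rounds.

\begin{corollary}
Consider a one-round protocol with answers of at most $s\ge1$ bits, whose verifier decides by a Boolean function of the input, the questions, and the answers. Suppose it has completeness at least $1-\eps/8$ and soundness at most $1-\eps$. Repeat it $n$ times in parallel, and accept if at most $\eps n/4$ copies reject. For $0<\delta\le1/2$, both errors are at most $\delta$ for some
\begin{enumerate}
\item[(i)] $n=O\big(\eps^{-2}\,s\log(2/\eps)\log(1/\delta)\big)$, if there are two provers with arbitrarily correlated questions;
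\item[(ii)] $n=O\big(\eps^{-1}k^4\,(s+\log(k/\eps))\log(1/\delta)\big)$, if there are $k$ Merlins with independent questions.
\end{enumerate}
\end{corollary}

\begin{proof}
On a yes-instance, the provers play the copies independently. The expected number of rejections is at most $\eps n/8$, so by the Chernoff bound it exceeds $\eps n/4$ with probability at most $e^{-\eps n/24}$.

On a no-instance, the game $G$ has value $1-\eps'$ for some $\eps'\ge\eps$. The verifier therefore accepts with probability at most $\tau_n(G)$. The rates in Theorems~\ref{thm:general} and~\ref{thm:free} increase with $\eps'$, and applying them with $q=2^s$ gives (i) and (ii).
\end{proof}

Neither power of $\eps$ can be lowered. This follows from the odd cycle game in case (i), and from $\omega(G^n)\ge\omega(G)^n$ in case (ii).

\section{Conclusions}

We showed that the rate of parallel repetition has exponent $2$ in $\eps$ for general two-player games, and exponent $1$ for free games with any number of players. Neither exponent requires the projection property.

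Our bounds are tight in $\eps$ only up to a logarithm. In Theorem~\ref{thm:general}, the logarithm comes from summing over the scales. In Theorem~\ref{thm:free}, it comes from naming the tests in a seed. We do not know whether the rates $\Omega(\eps^2/\log q)$ and $\Omega_k(\eps/\log q)$ always hold, and we have not optimized the factor $k^4$. It would also be interesting to find an analogue of Lemma~\ref{lem:clocks} for entangled players.

\appendix
\section{Useful Claims}\label{app:claims}

\begin{claim}\label{clm:hellinger}
For distributions $p,p'$ on a finite set, $h^2(p,p')\le D(p\|p')$. Moreover, every $\phi$ with values in $[0,1]$ satisfies $\E_{p'}\phi\le2\E_p\phi+2D(p\|p')$.
\end{claim}

\begin{proof}
By $\log z\le z-1$ and Jensen's inequality,
\[
h^2(p,p')=2-2\sum\sqrt{pp'}\le-2\log\sum\sqrt{pp'}\le D(p\|p').
\]
For the second statement, multiply the pointwise inequality $p'\le2p+2(\sqrt{p'}-\sqrt p)^2$ by $\phi$ and sum.
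\end{proof}

\begin{claim}\label{clm:info}
Let $P,Q$ be laws on a finite space with $D(Q\|P)\le K$. Expectations and information quantities refer to $Q$.
\begin{enumerate}
\item[(i)] If $U_1,\dots,U_N$ are independent given $\Omega$ under $P$, and $Z$ takes at most $M$ values, then
\[
\sum_j\E\,D(Q_{U_j\mid\Omega,Z}\|P_{U_j\mid\Omega})\le K+\log M.
\]
\item[(ii)] If $U$ and $U'$ are independent given $\Omega$ under $P$, then $I(U;U'\mid\Omega)\le K$.
\item[(iii)] For any conditional distribution $\rho(\cdot\mid Z')$, we have $I(U;Z\mid Z')\le\E\,D(Q_{U\mid Z,Z'}\|\rho(\cdot\mid Z'))$.
\end{enumerate}
\end{claim}

\begin{proof}
The relative entropy of a joint law from a product law equals the sum of the relative entropies of the marginals, plus the relative entropy of the joint law from the product of its own marginals. Both parts are nonnegative.

For (i), write $U=(U_1,\dots,U_N)$. The sum is at most
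\[
\E\,D(Q_{U\mid\Omega,Z}\|P_{U\mid\Omega})=\E\,D(Q_{U\mid\Omega}\|P_{U\mid\Omega})+I(U;Z\mid\Omega)\le K+\log M.
\]
For (ii), the same decomposition gives $I(U;U'\mid\Omega)\le\E\,D(Q_{UU'\mid\Omega}\|P_{UU'\mid\Omega})\le K$. For (iii), the right-hand side minus the left-hand side equals $\E\,D(Q_{U\mid Z'}\|\rho(\cdot\mid Z'))\ge0$.
\end{proof}

\begin{thebibliography}{BCCFM26}\small

\bibitem[AIM14]{AIM14} S.~Aaronson, R.~Impagliazzo, and D.~Moshkovitz. AM with multiple Merlins. \emph{CCC}, 2014.

\bibitem[AS19]{AS19} O.~Angel and Y.~Spinka. Pairwise optimal coupling of multiple random variables. Preprint, 2019.

\bibitem[BCCFM26]{BCCFM26} M.~Bernasconi, M.~Castiglioni, A.~Celli, G.~Farina, and G.~Malavolta. A subsampling theorem for constraint satisfaction problems with large arity. arXiv:2608.00203, 2026.

\bibitem[BG15]{BG15} M.~Braverman and A.~Garg. Small value parallel repetition for general games. \emph{STOC}, 2015.

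\bibitem[BHHS11]{BHHS11} B.~Barak, M.~Hardt, T.~Holenstein, and D.~Steurer. Subsampling mathematical relaxations and average-case complexity. \emph{SODA}, 2011.

\bibitem[BK26]{BK26} I.~Bender and R.~Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205, 2026.

\bibitem[BRRRS09]{BRRRS09} B.~Barak, A.~Rao, R.~Raz, R.~Rosen, and R.~Shaltiel. Strong parallel repetition theorem for free projection games. \emph{RANDOM}, 2009.

\bibitem[BRS11]{BRS11} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.

\bibitem[BW26]{BW26} X.~Bei and W.~Wu. The optimizer's windfall: Bounding hindsight gain under random restrictions. arXiv:2611.03468, 2026.

\bibitem[CWY15]{CWY15} K.-M.~Chung, X.~Wu, and H.~Yuen. Parallel repetition for entangled $k$-player games via fast quantum search. \emph{CCC}, 2015.

\bibitem[DS14]{DS14} I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. \emph{STOC}, 2014.

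\bibitem[FV02]{FV02} U.~Feige and O.~Verbitsky. Error reduction by parallel repetition: A negative result. \emph{Combinatorica} 22, 2002.

\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM} 45, 1998.

\bibitem[Gol26]{Gol26} N.~Golowich. The fine-grained complexity of approximate Nash equilibrium and free games. arXiv:2609.07136, 2026.

\bibitem[Hol09]{Hol09} T.~Holenstein. Parallel repetition: Simplification and the no-signaling case. \emph{Theory of Computing} 5, 2009. Preliminary version in \emph{STOC} 2007.

\bibitem[KT02]{KT02} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: Metric labeling and Markov random fields. \emph{J. ACM} 49, 2002.

\bibitem[Rao11]{Rao11} A.~Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM J. Comput.} 40, 2011.

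\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27, 1998.

\bibitem[Raz11]{Raz11} R.~Raz. A counterexample to strong parallel repetition. \emph{SIAM J. Comput.} 40, 2011. Preliminary version in \emph{FOCS} 2008.

\bibitem[RR12]{RR12} R.~Raz and R.~Rosen. A strong parallel repetition theorem for projection games on expanders. \emph{CCC}, 2012.

\bibitem[RT12]{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.

\bibitem[SST10]{SST10} N.~Srebro, K.~Sridharan, and A.~Tewari. Smoothness, low noise and fast rates. \emph{NIPS}, 2010.

\bibitem[Zha02]{Zha02} T.~Zhang. Covering number bounds of certain regularized linear function classes. \emph{JMLR} 2, 2002.

\end{thebibliography}
\end{document}
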